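\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}

\title[The Chapman--Ferraro problem]{Existence of Three-Dimensional Magnetic Cavities in the Chapman--Ferraro Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Chapman--Ferraro free boundary problem, which describes the cavity carved by a magnetic dipole in a uniform stream of plasma. The problem has been solved exactly in two dimensions, and only approximately in three.

For every strength and orientation of the dipole we prove that the three-dimensional problem has solutions. The magnetic field is continuous up to the boundary, the boundary is a Lipschitz graph locally near every point where the field does not vanish, and the pressure balance holds almost everywhere. These solutions are not unique: every sufficiently large radius occurs as the radius of the tail.

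When the dipole is parallel to the stream, we prove that there is exactly one classical axisymmetric solution. Its boundary is real-analytic off the axis, and its tail has radius $(12|M|)^{1/3}$, where $M$ is the normalized moment.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the free boundary problem
\begin{equation}\label{eq:CF}
\begin{cases}
\operatorname{curl}B=0,\quad \operatorname{div}B=0,&\text{in }\Omega\setminus\{0\},\\
B\cdot n=0,\quad |B|=n\cdot e,&\text{on }\partial\Omega.
\end{cases}
\end{equation}
The unknowns are a domain $\Omega\subset\R^3$ containing the origin, with outer normal $n$, and a field $B$ whose singularity at the origin is that of the dipole
\[
B_M=\nabla\phi_M,\qquad \phi_M(z)=-\frac{M\cdot z}{|z|^3}.
\]
The moment $M\ne0$ and the unit vector $e$ are given.

This is the model, going back to Chapman and Ferraro \cite{CF}, of the confinement of a planetary magnetic field by the solar wind. The wind blows in the direction $-e$, the domain $\Omega$ is the magnetosphere, and $\partial\Omega$ is the magnetopause. In suitable units, the last condition in \eqref{eq:CF} equates the magnetic pressure $|B|^2$ with the Newtonian impact pressure $(n\cdot e)^2$.

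The two-dimensional analogue of \eqref{eq:CF} was solved by conformal mapping by Zhigulev and Romishevskii \cite{ZR}, Dungey \cite{Dungey} and Hurley \cite{Hurley}. In three dimensions the boundary has been computed by approximate and numerical methods, notably by Spreiter and Briggs \cite{SB}, Midgley and Davis \cite{MD}, Mead and Beard \cite{MB} and, for a tilted dipole, Olson \cite{Olson}. To our knowledge, the existence of a three-dimensional solution has not been proved for any orientation of the dipole, in any class of surfaces. The impact pressure is not the first variation of an energy, and $|B|$ depends nonlocally on the boundary.

The aim of this paper is to prove existence. We obtain two results, by different methods.

The first result holds for every $M$. Write the boundary as a graph $x=X(y)$ over the plane orthogonal to $e$. The pressure balance then reads
\[
Q:=(1+|\nabla X|^2)\,|B|^2=1.
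\]
A sufficiently large smooth cavity satisfies $Q<1$. We corrugate its boundary by fine grooves which follow the magnetic field lines. The main estimate shows that such grooves change $\nabla X$ by a quantity of order one, while the change of $B$ is uniformly small up to the boundary. Hence they increase the average of $Q$, and an iteration produces a surface on which $Q=1$ almost everywhere.

The iteration is of the type introduced by Nash \cite{Nash}, and we pass to the limit by a mollification argument of M\"uller and \v Sver\'ak \cite{MS}. The special role of perturbations which are constant along field lines is familiar in plasma physics \cite{KS}. The effect of grooves on the impact pressure is well known in Newton's problem of least resistance \cite{BK}.

The second result concerns a dipole parallel to $e$. In this case the flux function, divided by the square of the distance from the axis, is harmonic in $\R^5$; see Weinstein \cite{Weinstein}. We integrate it along the stream, as Baiocchi \cite{Baiocchi} did for the dam problem. This gives an obstacle problem with a singular weight and a source on a half-line, from which we obtain a classical solution, its uniqueness, and the radius of its tail.

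We stress that, for a tilted dipole, we solve \eqref{eq:CF} only in the almost everywhere sense of Definition~\ref{def:sol}. We do not prove the existence of the piecewise smooth surface suggested by the numerical computations.

Section~\ref{sec:main} contains the definitions and the statements. In Section~\ref{sec:field} we study the field confined by a given smooth boundary, and in Section~\ref{sec:stab} its stability under corrugations. The existence theorem for an arbitrary orientation is proved in Section~\ref{sec:iter}. Section~\ref{sec:aligned} treats the aligned dipole, and Section~\ref{sec:open} lists some open problems. The standard results that we use are stated in the appendix.

\section{Functional setting and main results}\label{sec:main}

We write $z=(x,y)\in\R\times\R^2$ and $e=(1,0,0)$. Let $D_R=\{y\in\R^2:|y|<R\}$. A \emph{profile} with tail radius $R$ is a continuous function $X:D_R\to\R$ such that
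\[
X(0)>0,\qquad X(y)\to-\infty\quad\text{as }|y|\to R.
\]
It defines a cavity and its boundary,
\[
\Omega_X=\{(x,y):y\in D_R,\ x<X(y)\},\qquad S_X=\partial\Omega_X.
\]
Since $S_X$ is a graph, none of its points is hidden from the incoming stream. Where $X$ is differentiable, $n\cdot e=(1+|\nabla X|^2)^{-1/2}$.

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{eq:CF} consists of a profile $X$ and a field $B$ on $\Omega_X\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item $B-B_M$ is the gradient of a harmonic function in $\Omega_X$, the field $B$ is square integrable outside every neighborhood of the origin, and
\[
\int_{\Omega_X}B\cdot\nabla\zeta=0\qquad\text{for all }\zeta\in C_c^\infty(\R^3\setminus\{0\}).
\]
\item There is a relatively closed set $Z\subset D_R$ of measure zero such that $X$ is locally Lipschitz on $D_R\setminus Z$ and $B$ extends continuously to the graph over $D_R\setminus Z$.
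\item The trace $b(y)=B(X(y),y)$ satisfies
\begin{equation}\label{eq:bc}
b\cdot(1,-\nabla X)=0,\qquad (1+|\nabla X|^2)|b|^2=1\qquad\text{a.e. in }D_R.
\end{equation}
\end{enumerate}
The solution is \emph{classical} if $Z$ can be chosen finite and $X\in C^2(D_R\setminus Z)$.
\end{definition}

The set $Z$ accounts for the neutral points, where $B=0$ and the pressure balance requires an infinite slope.

We next introduce the smooth cavities from which the construction starts. Set
\[
X_R(y)=R\left(2-\frac1{1-|y|^2/R^2}\right).
\]
Let $\mathcal P_R$ be the class of smooth profiles which coincide with $X_R$ outside a compact subset of $D_R$. In Section~\ref{sec:field} we associate with each $X\in\mathcal P_R$ the field $B[X]$ of the dipole confined by $S_X$. It is smooth up to $S_X$, is tangent to $S_X$, and satisfies condition (1). We denote its trace by $b[X]$ and set
\[
Q[X]=(1+|\nabla X|^2)\,|b[X]|^2.
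\]
We call $X\in\mathcal P_R$ a \emph{subsolution} if $\sup Q[X]<1$.

\begin{theorem}[Existence for every orientation]\label{thm:A}
There is a constant $C_0$ such that the following assertions hold for every $M\in\R^3\setminus\{0\}$.
\begin{enumerate}
\item If $R\ge C_0|M|^{1/3}$, then $X_R$ is a subsolution.
\item For every subsolution $X_1\in\mathcal P_R$ and every $\varepsilon>0$, problem \eqref{eq:CF} has a solution $(X,B)$ with tail radius $R$ such that
\[
\sup|X-X_1|+\sup|b-b[X_1]|<\varepsilon.
\]
The field $B$ is continuous on $\overline{\Omega_X}\setminus\{0\}$, and one can take $Z=\{b=0\}$.
\end{enumerate}
In particular, \eqref{eq:CF} has a continuum of solutions.
\end{theorem}

Our second result singles out a regular solution when the data are axisymmetric.

\begin{theorem}[The aligned dipole]\label{thm:B}
Let $M\neq0$ be parallel to $e$. Then \eqref{eq:CF} has exactly one classical solution which is invariant under the rotations about the $x$-axis. Its tail radius is
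\[
R=(12|M|)^{1/3},
\]
and its profile is real-analytic in $D_R\setminus\{0\}$.
\end{theorem}

\begin{remark}
The two theorems show that the conditions \eqref{eq:CF} do not determine the magnetopause in the class of Definition~\ref{def:sol}, even for an aligned dipole. The impact law in \eqref{eq:CF} does not include repeated reflections of a particle. We make no claim about models which include them.
\end{remark}

\section{The confined field}\label{sec:field}

\subsection{Decay in the tail}

Let $X\in\mathcal P_R$. Choose $x_0<0$ so that $\Omega_X$ and $\Omega_{X_R}$ coincide in $\{x<x_0+1\}$. The sections $\Sigma_t=\Omega_X\cap\{x=t\}$, $t\le x_0$, are discs with radii between $R/2$ and $R$.

\begin{lemma}\label{lem:decay}
Let $u$ be harmonic in $\Omega_X\cap\{x<x_0\}$ and smooth up to $S_X$. Assume that $\partial_nu=0$ on this part of $S_X$ and that the Dirichlet integral $E_0$ of $u$ over this set is finite. Then
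\[
|\nabla u|+|D^2u|\le CE_0^{1/2}e^{cx}\qquad\text{for }x\le x_0-1,
\]
where $c>0$ depends only on $R$, and $C$ only on $R$ and $x_0$.
\end{lemma}

\begin{proof}
The flux $\int_{\Sigma_t}u_x$ does not depend on $t$. It vanishes because $E_0<\infty$. Let $\bar u(t)$ be the mean of $u$ on $\Sigma_t$, and let $E(t)$ be the Dirichlet integral over $\Omega_X\cap\{x<t\}$. By the Poincar\'e inequality on $\Sigma_t$,
\[
\Bigl|\int_{\Sigma_t}uu_x\Bigr|=\Bigl|\int_{\Sigma_t}(u-\bar u(t))u_x\Bigr|\le\frac1{2c}E'(t)
\]
for some $c=c(R)>0$. There is a sequence $t_j\to-\infty$ with $E'(t_j)\to0$. Green's formula between $\Sigma_{t_j}$ and $\Sigma_t$ therefore gives $2cE(t)\le E'(t)$. Thus
\[
E(t)\le E_0e^{2c(t-x_0)}.
\]
The lateral boundary is uniformly smooth, so local elliptic estimates give the pointwise bound.
\end{proof}

\subsection{Construction of the field}

Fix a smooth function $\chi$ which equals one near the origin and is supported in a closed ball contained in $\Omega_X$. Let $f_0=-\Delta(\chi\phi_M)$ away from the origin, and $f_0(0)=0$. Then $f_0\in C_c^\infty(\Omega_X)$. Moreover $\int f_0=0$, because the dipole has zero flux through small spheres.

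By the Lax--Milgram theorem, the problem
\[
\Delta u=f_0\quad\text{in }\Omega_X,\qquad \partial_nu=0\quad\text{on }S_X
\]
has a weak solution $u=u[X]$ with finite Dirichlet integral, unique up to a constant. It is smooth up to the boundary, and Lemma~\ref{lem:decay} applies to it. We define
\[
B[X]=\nabla(\chi\phi_M+u[X]).
\]
This field does not depend on $\chi$ and satisfies condition (1) of Definition~\ref{def:sol}. Writing $b[X]=(b^1,b')\in\R\times\R^2$, we have
\begin{equation}\label{eq:tangent}
b^1=b'\cdot\nabla X.
\end{equation}
In particular, $b'\ne0$ wherever $b[X]\ne0$.

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
For $R=1$ we have $|\nabla X_R|\le2(2-X_R)^2$. The field is linear in $M$ and decays exponentially in $x$. Hence $\sup Q[X_R]\le C|M|^2$ for $R=1$. By scaling,
\[
\sup Q[X_R]\le C|M|^2R^{-6}
\]
for all $R>0$, and the assertion follows.
\end{proof}

\subsection{The neutral set}

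\begin{lemma}\label{lem:null}
For every $X\in\mathcal P_R$, the set $\{b[X]=0\}$ has measure zero.
\end{lemma}

\begin{proof}
Otherwise this set has a point of density $y_0$. The smooth function $b[X]$ then vanishes to infinite order at $y_0$. Let $\phi=\chi\phi_M+u[X]$ and $z_0=(X(y_0),y_0)$. The Cauchy data of $\phi-\phi(z_0)$ on $S_X$ vanish to infinite order at $z_0$. Since $\phi$ is harmonic, so does $\phi-\phi(z_0)$ itself.

In boundary normal coordinates, the even reflection of $\phi$ solves an elliptic equation in divergence form with Lipschitz coefficients. By (A3), $\phi$ is constant near $z_0$, and hence in $\Omega_X\setminus\{0\}$. This contradicts $M\ne0$.
\end{proof}

\section{Stability under corrugations of the boundary}\label{sec:stab}

To compare fields defined on different cavities, we set
\[
V[X](s,y)=(\nabla u[X])(X(y)+s,y),\qquad s\le0,\quad y\in D_R,
\]
and
\[
\|V\|_*=\sup_{s,y}e^{-c(X_R(y)-R+s)}|V(s,y)|,
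\]
with $c$ as in Lemma~\ref{lem:decay}. The same function $\chi$ is used for all the profiles being compared. Note that
\[
b[X]=V[X](0,\cdot),\qquad \sup|V|\le\|V\|_*.
\]

\begin{proposition}\label{prop:stab}
Let $X\in\mathcal P_R$ and $b[X]=(b^1,b')$. Let $K\subset D_R$ be a finite union of disjoint closed discs. Let $a$ be smooth and supported in the interior of $K$, and let $\sigma$ be smooth near $K$, with
\begin{equation}\label{eq:sigma}
b'\cdot\nabla\sigma=0\qquad\text{on }K.
\end{equation}
Set
\[
X^\lambda=X+\lambda^{-1}a\sin(\lambda\sigma).
\]
Then there are $\beta\in(0,1)$ and $C$ such that, for all large $\lambda$,
\[
\|V[X^\lambda]-V[X]\|_*\le C\lambda^{-\beta}.
\]
\end{proposition}

\begin{proof}
All constants below are independent of $\lambda$. Write $\Omega=\Omega_X$, $\Omega^\lambda=\Omega_{X^\lambda}$ and $S^\lambda=\partial\Omega^\lambda$. We have
\begin{equation}\label{eq:Xl}
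|X^\lambda-X|\le C\lambda^{-1},\qquad |\nabla X^\lambda|\le C,\qquad |D^2X^\lambda|\le C\lambda\qquad\text{on }K.
\end{equation}
Extend $u[X]$ to a smooth function $\tilde u$ on a neighborhood of $\overline\Omega$, and set
\[
v=u[X^\lambda]-\tilde u\quad\text{in }\Omega^\lambda,\qquad f=\Delta v,\qquad g=\partial_nv|_{S^\lambda}.
\]

\smallskip
\emph{Step 1: the residuals.}
The function $f=f_0-\Delta\tilde u$ vanishes in $\Omega$. It is therefore supported within distance $C\lambda^{-1}$ of $S^\lambda$, and $|f|\le C\lambda^{-1}$.

The function $g=-n\cdot\nabla\tilde u$ vanishes outside the graph over $K$. For $y\in K$,
\[
\nabla\tilde u(X^\lambda(y),y)=b[X](y)+\omega_\lambda(y),\qquad |\omega_\lambda|\le C\lambda^{-1},\quad |\nabla\omega_\lambda|\le C.
\]
By \eqref{eq:tangent} and \eqref{eq:sigma}, the terms of order one in the normal component cancel:
\[
b[X]\cdot(1,-\nabla X^\lambda)=-\lambda^{-1}\sin(\lambda\sigma)\,b'\cdot\nabla a.
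\]
Together with \eqref{eq:Xl}, this gives
\begin{equation}\label{eq:res}
|f|+|g|\le C\lambda^{-1},\qquad |\nabla_yg|\le C.
\end{equation}

\smallskip
\emph{Step 2: energy and H\"older estimates.}
Decrease $x_0$ so that it is admissible in Lemma~\ref{lem:decay} for all the profiles $X^\lambda$, and so that $f$ and $g$ vanish in $\{x<x_0\}$. Let
\[
G^\lambda=\Omega^\lambda\cap\{x>x_0-3\}.
\]
These domains are uniformly bi-Lipschitz images of $\Omega\cap\{x>x_0-3\}$. Indeed, one can use the maps
\[
(x,y)\longmapsto\bigl(x+(X^\lambda-X)(y)\,\vartheta(x-X(y)),\,y\bigr),
\]
where $\vartheta$ is a cutoff equal to one near $0$. Thus the Poincar\'e and trace inequalities hold on $G^\lambda$ with uniform constants.

Normalize $v$ to have mean zero on $G^\lambda$. Since $\nabla v$ decays exponentially, Green's formula and \eqref{eq:res} give
\[
\int_{\Omega^\lambda}|\nabla v|^2=\int_{S^\lambda}gv-\int_{\Omega^\lambda}fv\le C\lambda^{-1}\|\nabla v\|_{L^2(\Omega^\lambda)}.
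\]
Consequently,
\begin{equation}\label{eq:energy}
\|\nabla v\|_{L^2(\Omega^\lambda)}+\|v\|_{L^2(G^\lambda)}\le C\lambda^{-1}.
\end{equation}
The boundaries $S^\lambda$ are uniformly Lipschitz. Hence (A1) yields $\beta\in(0,1)$ such that
\begin{equation}\label{eq:holder}
\|v\|_{C^\beta(\Omega^\lambda\cap\{x>x_0-2\})}\le C\lambda^{-1}.
\end{equation}

\smallskip
\emph{Step 3: the gradient.}
Let $z=(x,y)\in\Omega^\lambda$ with $x>x_0-1$, and let $\ell$ be its distance from $S^\lambda$. Suppose first that $\ell\ge C_1\lambda^{-1}$, with $C_1$ large. Then $v$ is harmonic in the ball of radius $\ell/2$ about $z$, and \eqref{eq:holder} gives
\[
|\nabla v(z)|\le C\lambda^{-1}\min(\ell,1)^{\beta-1}\le C\lambda^{-\beta}.
\]
Suppose next that $\ell<C_1\lambda^{-1}$, and dilate by the factor $\lambda$ about $z$. By \eqref{eq:Xl}, the dilated boundaries are uniformly $C^2$. On a ball of fixed radius, the dilated solution has oscillation at most $C\lambda^{-1-\beta}$. By \eqref{eq:res}, its Laplacian is bounded by $C\lambda^{-3}$, and its Neumann datum is bounded in $C^1$ by $C\lambda^{-2}$. Hence (A2) gives
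\[
\lambda^{-1}|\nabla v(z)|\le C\lambda^{-1-\beta}.
\]
For $x\le x_0-1$ we use \eqref{eq:energy} and Lemma~\ref{lem:decay}. Altogether,
\[
|\nabla v|\le C\lambda^{-\beta}e^{cx}\qquad\text{in }\Omega^\lambda.
\]
Finally, the bound on the second derivatives in Lemma~\ref{lem:decay} gives
\[
|\nabla\tilde u(X^\lambda+s,y)-\nabla\tilde u(X+s,y)|\le C\lambda^{-1}e^{c(X+s)}.
\]
Since $X-X_R$ is bounded, the last two estimates prove the proposition.
\end{proof}

\section{Existence for an arbitrary orientation}\label{sec:iter}

\subsection{Improvement of a subsolution}

\begin{proposition}\label{prop:step}
Let $X\in\mathcal P_R$ be a subsolution and let $\delta>0$. There is a subsolution $\widehat X\in\mathcal P_R$ such that
\[
\sup|\widehat X-X|<\delta,\qquad \|V[\widehat X]-V[X]\|_*<\delta,
\]
and
\begin{equation}\label{eq:gain}
\int_{D_R}Q[\widehat X]\ge\int_{D_R}Q[X]+\frac1{40}\int_{D_R}(1-Q[X])^2.
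\end{equation}
\end{proposition}

\begin{proof}
Write $b=b[X]$, $Q=Q[X]$ and $d=1-Q$, so that $0<\inf d\le d\le1$. By Lemma~\ref{lem:null}, the open set $\{b\ne0\}$ has full measure. Near each of its points the planar field $b'$ does not vanish, and therefore has a smooth first integral without critical points.

By Vitali's covering theorem, we can choose the following objects:
\begin{itemize}
\item a finite union $K\subset\{b\ne0\}$ of disjoint closed discs;
\item a function $\sigma$ satisfying \eqref{eq:sigma}, with $\nabla\sigma\ne0$ on $K$;
\item a smooth function $0\le\theta\le1$, supported in the interior of $K$, with $\int\theta^2d^2>\frac45\int d^2$.
\end{itemize}
We apply Proposition~\ref{prop:stab} with
\[
a=\frac{A}{|\nabla\sigma|},\qquad A=\frac{\theta d}{4|b|}.
\]
Setting $\nu=\nabla\sigma/|\nabla\sigma|$, we have
\[
\nabla X^\lambda=\nabla X+A\cos(\lambda\sigma)\nu+O(\lambda^{-1}).
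\]
The slope of $X$ grows only polynomially in $|X|$, while the weight in $\|\cdot\|_*$ is exponential. Hence, uniformly on $D_R$ as $\lambda\to\infty$,
\begin{equation}\label{eq:Ql}
Q[X^\lambda]=Q+2|b|^2A\cos(\lambda\sigma)\,\nabla X\cdot\nu+|b|^2A^2\cos^2(\lambda\sigma)+o(1).
\end{equation}
Since $|b||\nabla X|<1$ and $|b|A\le d/4$, we obtain
\[
Q[X^\lambda]\le Q+\frac d2+\frac{d^2}{16}+o(1)\le1-\frac7{16}\inf d+o(1).
\]
Thus $X^\lambda$ is a subsolution for large $\lambda$.

Since $\nabla\sigma\ne0$, the functions $\cos(\lambda\sigma)$ and $\cos^2(\lambda\sigma)$ converge weakly on $K$ to $0$ and $1/2$. By \eqref{eq:Ql},
\[
\lim_{\lambda\to\infty}\int Q[X^\lambda]=\int Q+\frac1{32}\int\theta^2d^2>\int Q+\frac1{40}\int d^2.
\]
We take $\widehat X=X^\lambda$ with $\lambda$ sufficiently large.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
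Decrease $\varepsilon$ so that the support of $\chi$ lies in $\Omega_{X_1-\varepsilon}$. We construct subsolutions $X_k$, $k\ge1$, and write $b_k$, $V_k$, $Q_k$ for the associated quantities. Let $(\rho_\tau)_{\tau>0}$ be a standard family of mollifiers on $\R^2$.

Given $X_k$, use Lemma~\ref{lem:null} to choose a compact set $K_k\subset D_R$ such that
\[
|D_R\setminus K_k|<2^{-k},\qquad \kappa_k:=\min_{K_k}|b_k|>0.
\]
Next, choose $0<\tau_k<2^{-k}R$ such that
\begin{equation}\label{eq:moll}
\int_{|y|<(1-2^{-k})R}|\rho_{\tau_k}*\nabla X_k-\nabla X_k|<2^{-k}.
\end{equation}
Let $X_{k+1}$ be given by Proposition~\ref{prop:step}, applied to $X_k$ with
\[
\delta=2^{-k-1}\min_{j\le k}\min\{\varepsilon,\kappa_j,\tau_j\}.
\]
Then $X_k$ converges uniformly to a profile $X$, and $V_k$ converges in the norm $\|\cdot\|_*$ to a continuous function $V$. With $b=V(0,\cdot)$,
\begin{equation}\label{eq:tails}
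\sup|X-X_k|\le2^{-k}\tau_k,\qquad \sup|b-b_k|\le2^{-k}\kappa_k.
\end{equation}
The estimate stated in the theorem follows in the same way.

\smallskip
\emph{The field.}
Define
\[
B(x,y)=\nabla(\chi\phi_M)(x,y)+V(x-X(y),y).
\]
This field is continuous on $\overline{\Omega_X}\setminus\{0\}$ and has trace $b$. It is square integrable away from the origin, because $\|V\|_*<\infty$.

The harmonic gradients $B[X_k]-B_M$ converge to $B-B_M$ locally uniformly in $\Omega_X$. Moreover, the fields $B[X_k]\one_{\Omega_{X_k}}$ are uniformly bounded away from the origin and converge almost everywhere to $B\one_{\Omega_X}$. Hence condition (1) of Definition~\ref{def:sol} holds.

\smallskip
\emph{The profile.}
By \eqref{eq:tails}, $b$ does not vanish on any $K_k$. Thus the closed set $Z=\{b=0\}$ has measure zero. Since $|\nabla X_k||b_k|<1$, the functions $X_k$ are eventually uniformly Lipschitz near each point of $D_R\setminus Z$. Therefore $X$ is locally Lipschitz there, and condition (2) holds.

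\smallskip
\emph{The boundary conditions.}
On a compact subset of $D_R\setminus Z$, and for large $k$, write
\[
\nabla X_k-\nabla X=(\nabla X_k-\rho_{\tau_k}*\nabla X_k)+\nabla\rho_{\tau_k}*(X_k-X)+(\rho_{\tau_k}*\nabla X-\nabla X).
\]
All three terms tend to zero in $L^1$. For the first we use \eqref{eq:moll}, for the second \eqref{eq:tails}, and for the third the local boundedness of $\nabla X$. Furthermore, summing \eqref{eq:gain} gives
\[
\sum_{k\ge1}\int_{D_R}(1-Q_k)^2\le40\,|D_R|.
\]
Along a subsequence, therefore, $\nabla X_k\to\nabla X$ and $Q_k\to1$ almost everywhere. Passing to the limit in \eqref{eq:tangent} and in the definition of $Q_k$ yields \eqref{eq:bc}.
\end{proof}

\section{The aligned dipole}\label{sec:aligned}

Replacing $B$ by $-B$ if necessary, we assume that $M=me$ with $m>0$. Throughout this section,
\[
R=(12m)^{1/3}.
\]

\subsection{Reduction to five dimensions}

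Let $r=|y|$. An axisymmetric divergence-free field without azimuthal component has a flux function $\psi=r^2v(x,r)$:
\begin{equation}\label{eq:flux}
B=\frac{\psi_r}r\,e-\frac{\psi_x}{r^2}\,(0,y)=(2v+rv_r)\,e-v_x\,(0,y).
\end{equation}
The field is curl-free if and only if
\[
v_{xx}+v_{rr}+\frac3rv_r=0.
\]
This means that $v$ is harmonic as a function of $\xi=(x,\eta)\in\R\times\R^4$, with $r=|\eta|$. We use the same letter for an axisymmetric set in $\R^3$, for its meridian section, and for the corresponding set in $\R^5$.

The dipole corresponds to
\[
\Gamma(\xi)=m|\xi|^{-3},\qquad -\Delta\Gamma=8\pi^2m\,\delta_0.
\]
The boundary conditions will take the form
\begin{equation}\label{eq:vbc}
v=0,\qquad r|\nabla v|=n\cdot e.
\end{equation}

Let $\Lambda=\{x\le0,\ \eta=0\}$, and let $\mu$ be $8\pi^2m$ times the length measure on $\Lambda$. Its potential is
\[
P(\xi)=\int_x^\infty\Gamma(t,\eta)\,dt=\frac{m}{|\xi|(|\xi|+x)},\qquad -\Delta P=\mu.
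\]
We also need the function
\[
W(r)=
\begin{cases}
\dfrac{2m}{r^2}+\dfrac r3-\dfrac R2,&r<R,\\[2mm]
0,&r\ge R.
\end{cases}
\]
The choice of $R$ gives $W(R)=W'(R)=0$. Hence $W>0$ for $r<R$, and
\begin{equation}\label{eq:W}
\Delta_\eta W=r^{-1}\one_{\{r<R\}}-8\pi^2m\,\delta_0\qquad\text{in }\R^4.
\end{equation}

\subsection{The obstacle problem}

We call $\tilde w\ge0$ a \emph{supersolution} if $\tilde w-P-r/3$ is superharmonic in $\R^5$. Since $\Delta r=3/r$, this amounts to
\[
\Delta\tilde w\le r^{-1}-\mu.
\]
Both $P$ and $W$ are supersolutions.

The function $-P-r/3$ is continuous, with values in $[-\infty,\infty)$, and it is integrable on the spheres centered at the origin. Its superharmonic majorants are therefore locally uniformly bounded below. By (A4), there is a least such majorant $h$, and
\[
w=h+P+\frac r3
\]
is the least supersolution. It depends only on $(x,r)$, and $h$ is harmonic in the open set
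\[
\Omega=\{w>0\}.
\]
Since $h\le-r/3$, the function $h$ is locally bounded. In particular, $\Lambda\subset\Omega$.

Off the axis, (A5) shows that $w$ is locally $C^{1,1}$ and that $\Delta w=r^{-1}\one_\Omega$. The axis is polar, so by (A4) the measure $\Delta h$ does not charge it. Thus, in $\R^5$,
\begin{equation}\label{eq:w}
\Delta h=-r^{-1}(1-\one_\Omega),\qquad \Delta w=r^{-1}\one_\Omega-\mu.
\end{equation}
Since $r^{-1}\in L^3_{\rm loc}(\R^5)$, the function $h$ is continuous.

\begin{lemma}\label{lem:mono}
The function $v=-\partial_xw$ satisfies $0\le v\le\Gamma$. The difference $v-\Gamma$ is harmonic in $\Omega$, and $v>0$ in $\Omega$. Moreover,
\[
\Omega=\{r<R,\ x<X(r)\}
\]
for a function $X:[0,R)\to(-\infty,\infty]$.
\end{lemma}

\begin{proof}
For $t>0$, the functions
\[
w(x-t,\eta)\qquad\text{and}\qquad w(x+t,\eta)+\int_x^{x+t}\Gamma(t',\eta)\,dt'
\]
are supersolutions. By minimality they majorize $w$, and this gives $0\le v\le\Gamma$. In $\Omega$, the function $v-\Gamma=-\partial_xh$ is harmonic.

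Since $w\le W$, we have $\Omega\subset\{r<R\}$. The increasing limit $w_\infty(\eta)$ of $w$ as $x\to-\infty$ satisfies
\[
0\le w_\infty\le W,\qquad \Delta_\eta w_\infty\le r^{-1}-8\pi^2m\,\delta_0.
\]
By \eqref{eq:W}, the difference $W-w_\infty$ is nonnegative and subharmonic in $\{r<R\}$, and it tends to zero at the boundary. Hence $w_\infty=W$.

It follows that $\Omega$ is a subgraph over the whole ball $\{r<R\}$. In particular, $\Omega\setminus\{0\}$ is connected, and the strong maximum principle gives $v>0$.
\end{proof}

We shall use the following form of the nondegeneracy of $w$.

\begin{lemma}\label{lem:nondeg}
Let $\xi_0=(x_0,\eta_0)\in\Omega$, with $|\eta_0|<r_1$, and let $0<\rho<x_0$. Assume that $w=0$ at the points with $r=r_1$ and $x\ge x_0-\rho$. Then
\[
\frac{\rho^2}{10r_1}\le\frac m{2(x_0-\rho)^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:w}, the function
\[
w-\frac{|\xi-\xi_0|^2}{10r_1}
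\]
is subharmonic in $\Omega\cap\{r<r_1\}\cap\{|\xi-\xi_0|<\rho\}$. It is positive at $\xi_0$, and it is nonpositive wherever $w=0$. It is therefore positive at some point of the sphere $|\xi-\xi_0|=\rho$. At that point, $w\le P\le m/(2x^2)$.
\end{proof}

Taking $r_1=R$ and $\rho=1$, we see that $X$ is bounded above.

\subsection{Regularity of the free boundary}

The proof of the next lemma adapts the argument of Alt \cite{Alt} and Caffarelli \cite{Caff98} for monotone solutions.

\begin{lemma}\label{lem:reg}
The function $X$ is real-analytic on $(0,R)$ and tends to $-\infty$ as $r\to R$. The conditions \eqref{eq:vbc} hold on $\partial\Omega\cap\{r>0\}$.
\end{lemma}

\begin{proof}
Let $\xi_0\in\partial\Omega$ be off the axis. Let $U$ be an open ball of radius $\rho$ about $\xi_0$ whose closure does not meet the axis. For a unit vector $\nu$, set
\[
g=Lv-\partial_\nu w-Nw.
\]
This function is continuous in $U$ and vanishes outside $\Omega$. We fix $N>0$, independent of $\nu$, such that
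\[
\Delta g=-\partial_\nu(r^{-1})-Nr^{-1}\le-1\qquad\text{in }\Omega\cap U.
\]
The compact set $\overline U\cap\{|\nabla w|+Nw\ge\rho^2/40\}$ is contained in $\Omega$, where $v>0$. We can therefore fix $L>0$, independent of $\nu$, such that $g\ge-\rho^2/40$ in $U$.

Suppose that $g(\xi_1)<0$ for some $\xi_1$ with $|\xi_1-\xi_0|<\rho/2$. The function $g+|\xi-\xi_1|^2/10$ is superharmonic in $\Omega\cap\{|\xi-\xi_1|<\rho/2\}$. It is nonnegative on the boundary of this set and negative at $\xi_1$, which is impossible. Hence
\[
L\partial_xw+\partial_\nu w\le0\qquad\text{near }\xi_0,\text{ for all }\nu.
\]
Thus $w$ is nonincreasing along a cone of directions about the $x$-axis. Near $\xi_0$, the boundary is consequently a Lipschitz graph over a full neighborhood of $\eta_0$, with $\Omega$ below it.

Since $\Omega\subset\{r<R\}$, no point of $\partial\Omega$ has $r=R$. Hence $X\to-\infty$ as $r\to R$. Moreover, $X$ is locally Lipschitz on $(0,R)$, and therefore analytic by (A6).

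On the free boundary we have $\nabla w=0$ and $\Delta w=r^{-1}$, so that $D^2w=r^{-1}n\otimes n$. This gives $v=0$ and $\nabla v=-r^{-1}(n\cdot e)\,n$, which is \eqref{eq:vbc}.
\end{proof}

\begin{lemma}\label{lem:axis}
The function $X$ is continuous at $r=0$, and $X(0)>0$.
\end{lemma}

\begin{proof}
The origin is an interior point of $\Omega$. Hence $X$ is bounded below by a positive constant near $r=0$.

Let $r_1$ be small and $0\le r<r_1$. If $X(r)>X(r_1)+\rho$, we can apply Lemma~\ref{lem:nondeg} at a point with $|\eta_0|=r$ and $x_0=X(r_1)+\rho$. It gives $\rho^2\le Cr_1$. Therefore
\[
X(r)\le X(r_1)+C\sqrt{r_1}\qquad\text{for }0\le r<r_1.
\]
It follows that the limit $X(0+)$ exists and that $X(0)\le X(0+)$.

Suppose that $X(0)<X(0+)$, and consider a point of the axis with $X(0)<x<X(0+)$. Near this point, the complement of $\Omega$ is contained in the axis. By \eqref{eq:w}, both $h$ and $v=\Gamma-\partial_xh$ are harmonic there. Since $v>0$ off the axis, $v>0$ on the axis as well. But $w$ vanishes on this segment of the axis, so $v=0$ there. This is a contradiction.
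\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
\emph{Existence.}
By Lemmas~\ref{lem:reg} and \ref{lem:axis}, $X(|y|)$ is a profile with tail radius $R$. Define $B$ by \eqref{eq:flux}. By Lemma~\ref{lem:mono}, $B-B_M$ is smooth, curl-free and divergence-free in the simply connected domain $\Omega$. Off the axis, $B$ is smooth up to the boundary, and \eqref{eq:vbc} gives
\[
B\cdot n=0,\qquad |B|=r|\nabla v|=n\cdot e.
\]

It remains to verify the integrability and the weak formulation. In the meridian section, $\psi=r^2v$ satisfies $\operatorname{div}(r^{-1}\nabla\psi)=0$ and vanishes on the free boundary. Hence, for every Lipschitz function $\theta$ with compact support in $\{r>0\}$,
\[
\iint\theta^2\frac{|\nabla\psi|^2}r\,dx\,dr\le4\iint\frac{\psi^2|\nabla\theta|^2}r\,dx\,dr.
\]
Take for $\theta$ the product of three cutoffs: a fixed one which removes a neighborhood of the origin, one which removes $\{r<\epsilon\}$, and one which removes $\{x<-\ell\}$. Since
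\[
0\le\psi\le mr^2|z|^{-3},
\]
the right-hand side stays bounded as $\epsilon\to0$ and $\ell\to\infty$. As $|B|=|\nabla\psi|/r$, the field is square integrable away from the origin.

The integral identity in Definition~\ref{def:sol} holds for test functions which vanish near the point $(X(0),0)$. It extends to all test functions, because a point has zero capacity in $\R^3$.

\smallskip
\emph{Uniqueness.}
Let $(\widetilde X,\widetilde B)$ be a classical axisymmetric solution, with cavity $\widetilde\Omega$ and any tail radius. By symmetry, we may take $Z=\{0\}$. The field is a gradient, so it has no azimuthal component. It therefore has a flux function $\tilde\psi=r^2\tilde v$, where $\tilde v-\Gamma$ is harmonic in $\widetilde\Omega\subset\R^5$.

Off the axis, $\tilde\psi$ equals a constant $\psi_0$ on the boundary. In the meridian section, every circle of small radius $\rho$ about $(\widetilde X(0),0)$ contains an arc in $\widetilde\Omega$ which joins the axis to the free boundary. The integral of $r^{-1}|\nabla\tilde\psi|^2$ along this arc is at least $\psi_0^2/(\pi\rho^2)$. Since $\widetilde B$ is square integrable near this point, $\psi_0=0$.

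Extend $\tilde v$ by zero. Hardy's inequality
\[
\int_0^\infty r^{-3}\psi^2\,dr\le\int_0^\infty r^{-1}\psi_r^2\,dr,\qquad \psi(0)=0,
\]
applied after cutting off the singularity, shows that $\tilde v$ belongs to $H^1$ outside every neighborhood of the origin in $\R^5$. Testing the equation with the negative part of $\tilde v$ gives $\tilde v\ge0$. The pressure balance therefore becomes $\partial_n\tilde v=-r^{-1}n\cdot e$. It follows that
\begin{equation}\label{eq:vtilde}
\Delta\tilde v=-8\pi^2m\,\delta_0-\partial_x\bigl(r^{-1}\one_{\widetilde\Omega}\bigr)
\end{equation}
off the axis and near the origin. Since $r^{-1}\in L^2_{\rm loc}(\R^5)$, the difference of the two sides is an element of $H^{-1}_{\rm loc}$ supported on the axis. The axis has zero capacity, so \eqref{eq:vtilde} holds in all of $\R^5$.

Set
\[
\tilde w(x,\eta)=\int_x^\infty\tilde v(t,\eta)\,dt.
\]
Then $\tilde w\ge0$ vanishes outside $\widetilde\Omega$, and
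\[
\Delta\tilde w=r^{-1}\one_{\widetilde\Omega}-\mu.
\]
Thus $\tilde w$ is a supersolution, and $\tilde w\ge w$. In particular, $\Omega\subset\widetilde\Omega$ up to a null set. By \eqref{eq:w}, the difference $\tilde w-w$ is nonnegative and subharmonic in $\R^5$.

The function $\tilde v$ is integrable near the origin, square integrable elsewhere, and supported in a half-cylinder. Hence the integral of $\tilde w$ over the ball of radius $\rho$ is $O(\rho^{3/2})$ as $\rho\to\infty$. The mean value inequality now gives $\tilde w=w$. Consequently $\tilde v=v$, and the two solutions coincide.
\end{proof}

\subsection{Comparison with the subsolutions}

The classical solution has a narrower tail than any of the solutions constructed in Theorem~\ref{thm:A}.

\begin{proposition}\label{prop:min}
Let $M\in\R^3\setminus\{0\}$ and $R'>0$. If $\mathcal P_{R'}$ contains a subsolution, then
\[
R'>(12|M\cdot e|)^{1/3}.
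\]
\end{proposition}

\begin{proof}
Let $X$ be a subsolution and let $B[X]=\nabla\phi$. By Lemma~\ref{lem:decay}, we can normalize $\phi$ so that it decays exponentially in the tail. Set $F(y)=\phi(X(y),y)$. Green's formula for $\phi$ and the harmonic function $x$, on $\Omega_X$ minus a small ball about the origin, gives
\[
\int_{D_{R'}}F\,dy=-4\pi\,M\cdot e.
\]
Moreover, $|\nabla F|\le Q[X]^{1/2}<1$, and $F\to0$ on $\partial D_{R'}$. Hence $|F(y)|<R'-|y|$, and
\[
4\pi|M\cdot e|<\frac{\pi}3(R')^3.\qedhere
\]
\end{proof}

\section{Open problems}\label{sec:open}

The main remaining question is whether a tilted dipole admits a classical solution. This is open even for a small tilt, where one would have to perturb the solution of Theorem~\ref{thm:B} near its point on the axis and along its tail. Proposition~\ref{prop:min} suggests a second approach, namely to minimize the cross-section of the tail among subsolutions, allowing sections other than discs. It would be interesting to know whether this selects a regular surface. Finally, we do not know whether the aligned dipole has classical solutions which are not axisymmetric.

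\appendix

\section{Elliptic estimates and the obstacle problem}

We state the known results used above. In (A1) and (A2), $U'\Subset U$ are concentric balls, and $v\in H^1(G\cap U)$ is a weak solution of
\[
\Delta v=f\quad\text{in }G\cap U,\qquad \partial_nv=g\quad\text{on }\partial G\cap U.
\]

\begin{enumerate}
\item[(A1)] If $G$ is a Lipschitz domain, then
\[
\|v\|_{C^\beta(G\cap U')}\le C\bigl(\|v\|_{L^2(G\cap U)}+\|f\|_\infty+\|g\|_\infty\bigr).
\]
The constants $\beta\in(0,1)$ and $C$ depend only on the radii and on the Lipschitz character of $G$. This is the De Giorgi--Nash estimate \cite[Theorem 8.24]{GT}, applied after flattening the boundary and reflecting.

\item[(A2)] If $G$ is a $C^2$ domain, then
\[
\|\nabla v\|_{L^\infty(G\cap U')}\le C\Bigl(\operatorname*{osc}_{G\cap U}v+\|f\|_\infty+\|g\|_{C^1}\Bigr),
\]
where $C$ depends only on the radii and on the $C^2$ character of $G$; see \cite{Lieberman}.

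\item[(A3)] Let $A$ be a symmetric, uniformly elliptic matrix with Lipschitz entries. A weak solution of $\operatorname{div}(A\nabla v)=0$ which vanishes to infinite order at an interior point vanishes near that point \cite{GL}.

\item[(A4)] Let $\omega:\R^5\to[-\infty,\infty)$ be continuous. Assume that the family of its superharmonic majorants is nonempty and locally uniformly bounded below. Then this family has a least element $h$, which is harmonic in the open set $\{h>\omega\}$. The Riesz measure of a locally bounded superharmonic function does not charge polar sets. See \cite[Chapter 5]{AG}.

\item[(A5)] In an open set where $\omega$ is smooth, the function $h$ in (A4) is locally $C^{1,1}$, and $\Delta h=\Delta\omega$ almost everywhere on $\{h=\omega\}$; see \cite{Caff98}.

\item[(A6)] Let $w\ge0$ be a $C^{1,1}$ solution of $\Delta w=f\one_{\{w>0\}}$, where $f$ is positive and real-analytic. Let $\xi_0$ be a free boundary point at which $\{w=0\}$ has positive density. Then, near $\xi_0$, the free boundary is $C^1$ and $w$ is $C^2$ up to it \cite{Caff77}. The free boundary is then real-analytic \cite{KN}.
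\end{enumerate}

\end{document}
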